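\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\lb}[1]{\langle#1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp volume growth for translators]{Sharp volume growth and volume comparison for translating solitons}
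\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53E10}
\keywords{translators, volume growth, entropy, bowl soliton, mean curvature flow}

\begin{abstract}
We show that the bowl soliton has the least volume growth of all translators. First, we prove that geodesic balls in a complete $n$-dimensional translator of any codimension grow at least like $r^{(n+1)/2}$. We find the sharp asymptotic constant and show that only the bowl soliton attains it. We also bound the entropy sharply in terms of the volume growth. Finally, for hypersurfaces, we prove that the part of a translator lying less than $h$ above any of its points has at least the volume of the bowl cap of height $h$. This holds for every $h>0$, with equality only for the bowl.
\end{abstract}

\maketitle

\section{Introduction}

Let $\E$ be the last coordinate vector of $\R^N$ and let $z=\lb{X,\E}$ be the height function. An immersed submanifold $\Sigma^n\subset\R^N$ is a \textit{translator} if its mean curvature vector satisfies
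\begin{equation}\label{eq:tr}
\bH=\E^\perp .
\end{equation}
Equivalently, $\Sigma+t\E$ is a mean curvature flow (``MCF''). Translators model slowly forming singularities of the flow. For $n=1$ they are vertical lines and grim reapers, so we assume $n\ge2$ throughout.

The basic example is the \textit{bowl soliton} $\cB\subset\R^{n+1}$, the rotationally symmetric entire graph with its tip at the origin \cite{AW,CSS}. It is asymptotic to a paraboloid. A ball of radius $r$ in $\cB$, intrinsic or extrinsic, has volume $(\beta_n+o(1))\,r^{(n+1)/2}$, where
\[
\beta_n=\frac{2}{n+1}\,|\Sp^{n-1}|\,\big(2(n-1)\big)^{\frac{n-1}{2}} .
\]

In this paper we show that the bowl is extremal in three respects: volume growth, volume growth relative to entropy, and volume below a given height.

\vspace{2mm}
The first part concerns the volume of balls. Guang \cite[Theorem 1.1]{G} proved that a complete properly immersed translating hypersurface has volume at least $Cr$ in an extrinsic ball of radius $r\ge1$, where $C$ depends on the translator and on the center. Linear growth holds more generally for complete noncompact submanifolds of bounded mean curvature \cite{CL}, and Xin \cite{X} studied volume growth in a conformal metric. We know of no better general lower bound for translators. For steady gradient Ricci solitons with bounded Nash entropy, Bamler, Chan, Ma and Zhang \cite{BCMZ} obtained the optimal exponent $(n+1)/2$.

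We obtain the optimal exponent, the optimal constant and the case of equality. No assumption on properness, entropy or codimension is needed. Let $B_r(p)$ be the geodesic ball of $\Sigma$, and set
\[
\alpha(\Sigma)=\liminf_{r\to\infty}\ r^{-\frac{n+1}{2}}\Vol(B_r(p))\in[0,\infty].
\]
For connected $\Sigma$ this does not depend on $p$.

\begin{theorem}\label{thm:growth}
Let $\Sigma^n\subset\R^N$ be a complete connected immersed translator. There is $c_n>0$, depending only on $n$, such that
\begin{equation}\label{eq:uniform}
\Vol(B_r(p))\ge c_n\,r^{\frac{n+1}{2}}\qquad\text{for all }p\in\Sigma,\ r\ge1 .
\end{equation}
Moreover,
\begin{equation}\label{eq:sharp}
\alpha(\Sigma)\ge\beta_n ,
\end{equation}
with equality if and only if $\Sigma$ is a bowl soliton in an $(n+1)$-dimensional affine subspace.
\end{theorem}

A geodesic ball lies in the extrinsic ball of the same radius. Hence the theorem, including the case of equality, also holds for extrinsic balls.

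\vspace{2mm}
The second part relates volume growth to the entropy
\[
\lambda(\Sigma)=\sup_{X_0\in\R^N,\ s>0}(4\pi s)^{-\frac n2}\int_\Sigma\ee^{-\frac{|X-X_0|^2}{4s}} .
\]

\begin{theorem}\label{thm:entropy}
Every complete connected immersed translator $\Sigma^n\subset\R^N$ satisfies
\[
\frac{2}{n+1}\,(4\pi\ee)^{\frac{n-1}{2}}\,\lambda(\Sigma)\le\alpha(\Sigma).
\]
\end{theorem}

Guang \cite{G} computed that $\lambda(\cB)=\lambda(\Sp^{n-1})$, so equality holds for the bowl.

\vspace{2mm}
In the last part we prove that, for hypersurfaces, the bowl is extremal at every scale and not only at infinity.

\begin{theorem}\label{thm:comp}
Let $\Sigma^n\subset\R^{n+1}$ be a complete connected immersed translator passing through the origin. Then for every $h>0$,
\[
\Vol(\Sigma\cap\{z<h\})\ge\Vol(\cB\cap\{z<h\}).
\]
If equality holds for one $h>0$, then $\Sigma=\cB$.
\end{theorem}

The proof also shows that a compact translator of depth $h$, with boundary in a horizontal hyperplane, has at least the volume of the bowl cap of height $h$. For graphs in $\R^3$, L\'opez \cite{Lo} proved the lower bound $4\pi h$, which is the leading term of ours as $h\to0$. The closest parabolic result is the sharp extinction time estimate of Choi, Du, Park and Youn \cite{CDPY}, whose proof, like ours, uses minimizing hulls.

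Both sharp constants come from a lower bound for $\int|\bH|^2$ in terms of volume. For smooth closed submanifolds this bound was proved by Case and Mengesha \cite{CaM}. We need it in the presence of singularities and give a different proof, using Brendle's ABP method \cite{B1,B2}. The proof of Theorem \ref{thm:comp} also borrows Almgren's idea \cite{Alm} of studying a cycle that is extremal for an isoperimetric inequality. The case of equality in Theorem \ref{thm:growth} relies on the classification of ancient flows in \cite{CHH,CHHW,CM}.

\begin{remark}
We do not prove Theorem \ref{thm:comp} in higher codimension. Nor do we prove an exact comparison with the bowl for balls of each fixed radius.
\end{remark}

\section{Background and Preliminaries}

\subsection{Notation and conventions}
We write $k=n-1$. Volumes of immersed submanifolds are counted with multiplicity, and $|M|$ is the mass of a varifold $M$. The mean curvature vector is normalized by $\int\dv_MZ=-\int\lb{\bH,Z}$. We define $\theta\in[0,\pi/2]$ by $\sin\theta=|\nabla z|$.

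On a translator, $\Delta z=1-|\nabla z|^2$, so $\dv(\ee^z\nabla z)=\ee^z$. Set
\[
V(t)=\Vol(\{z<t\}),\qquad P(t)=\int_{\{z<t\}}\ee^{z-t}.
\]
By Fubini's theorem,
\begin{equation}\label{eq:VP}
V(h)=P(h)+\int_{-\infty}^hP(t)\,dt .
\end{equation}
If the sublevel sets of $z$ are compact near a regular value $t$, the divergence theorem and the co-area formula give
\begin{equation}\label{eq:flux}
P(t)=\int_{\{z=t\}}\sin\theta,\qquad P'(t)+P(t)=\int_{\{z=t\}}\frac1{\sin\theta}.
\end{equation}

\subsection{The bowl soliton}
The bowl is the graph of $f_0(|x|)$, where $f_0'>0$ on $(0,\infty)$, $f_0(r)\sim r^2/2n$ as $r\to0$, and $f_0'(r)\sim r/k$ as $r\to\infty$ \cite{AW,CSS}. Let $V_0$ and $P_0$ be the functions $V$ and $P$ of $\cB$. The level set at height $t$ is a sphere of radius $r=f_0^{-1}(t)$ and area $L(t)=|\Sp^k|r^k$. By (\ref{eq:flux}),
\begin{equation}\label{eq:P0}
P_0=L\sin\theta,\qquad P_0'=\frac{L^2}{P_0}-P_0>0 .
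\end{equation}
Define $\Phi$ by $\Phi(L(t))=P_0(t)$. It is an increasing homeomorphism of $[0,\infty)$, smooth on $(0,\infty)$. Since $L'=kL\cot\theta/r$, we have $\Phi'=r\cos\theta/k>0$. Therefore
\begin{equation}\label{eq:Phi}
\frac{\Phi(A)^2}{A^2}+\frac{k^2}{r^2}\,\Phi'(A)^2=1\qquad\text{when }A=|\Sp^k|r^k .
\end{equation}

Let $m_k=|\Sp^k|(2k)^{k/2}$ be the area of the self-shrinking $k$-sphere. Then
\begin{equation}\label{eq:mk}
\beta_n=\frac{2\,m_k}{n+1},\qquad m_k=(4\pi\ee)^{\frac k2}\lambda(\Sp^k),\qquad\lambda(\Sp^k)<2 .
\end{equation}
For the last inequality see \cite{St}.

\subsection{Blow-downs}\label{sec:bd}
Let $\Sigma$ be a properly immersed translator of finite entropy. We will use the following known results.

\begin{itemize}
\item[(A)] \cite{Hu,I1,I2} Every sequence $s_i\to\infty$ has a subsequence along which the flows $s_i^{-1/2}(\Sigma+s_it\E)$, $t<0$, converge to a Brakke flow $\sqrt{-t}\,\cM$. Here $\cM$ is an integral $n$-varifold with $\bH=-X^\perp/2$, called a \textit{blow-down} of $\Sigma$. The measures converge for every $t<0$. For almost every $t$, a further subsequence converges as varifolds, with $\bH$ locally bounded in $L^2$.
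\item[(B)] \cite{W2} Having no boundary mod $2$ is preserved under limits of integral varifolds with locally bounded first variations. In particular, $\cM$ and its tangent cones have no boundary mod $2$.
\item[(C)] Suppose that $\Sigma$ is embedded, that $\lambda(\Sigma)=\lambda(\Sp^k)$, and that one blow-down is the multiplicity one cylinder $\Sp^k(\sqrt{2k})\times\R$. By \cite{CM}, the flow $\Sigma+t\E$ lies in an $(n+1)$-dimensional affine subspace. By \cite[Theorem 1.2]{CHH} for $n=2$ and \cite[Theorem 1.5]{CHHW} for $n\ge3$, it is a shrinking cylinder, an ancient oval or a bowl. Only the last of these is eternal, so $\Sigma$ is a bowl soliton.
\end{itemize}

\section{Volume growth}

In this section and in Section \ref{sec:const}, $\Sigma^n\subset\R^N$ is a complete connected translator and $p\in\Sigma$. We first localize Huisken's monotonicity formula \cite{Hu} to geodesic balls, using a moving cutoff as in Davies--Gaffney estimates.

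Fix a smooth non-increasing function $\eta$ with $\eta=1$ on $(-\infty,-1]$ and $\eta=0$ on $[0,\infty)$. For $q\in\R^N$ and $s,\Lambda>0$, set $\rho=\dist_\Sigma(\cdot,p)+|p-q|$ and
\[
G=(4\pi s)^{-\frac n2}\ee^{-\frac{|X-q-s\E|^2}{4s}},\qquad u=\eta\Big(\frac{\rho-s}{\sqrt s}-\Lambda\Big).
\]
Define
\[
\Theta_{q,\Lambda}(s)=\int_\Sigma uG,\qquad \Theta_q(s)=\int_\Sigma G .
\]
Then $\Theta_{q,\Lambda}(s)$ increases to $\Theta_q(s)$ as $\Lambda\to\infty$, and $\lambda(\Sigma)=\sup_{q,s}\Theta_q(s)$.

\begin{lemma}\label{lem:mono}
The functions $\Theta_{q,\Lambda}$ and $\Theta_q$ are non-decreasing in $s$. For every $R>0$,
\begin{equation}\label{eq:vol}
\int_0^R(4\pi s)^{\frac k2}\,\Theta_{q,\Lambda}(s)\,ds\le\Vol\big(B_{R+\Lambda\sqrt R}(p)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $Z=(X-q+s\E)/2s$. Then $\nabla G=-G(Z-\E)^T$ and
\[
\partial_sG=G\Big(-\frac n{2s}+\lb{Z,Z-\E}\Big).
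\]
By (\ref{eq:tr}), $\dv Z^T=\frac n{2s}+\lb{\E^\perp,Z}$. Combining these gives
\[
\partial_sG+\dv(GZ^T)=G\,|Z^\perp|^2 .
\]
The function $u$ is Lipschitz, and it has compact support because $\Sigma$ is complete. Hence
\[
\frac d{ds}\Theta_{q,\Lambda}\ge\int_\Sigma\big(\partial_su+\lb{\nabla u,Z}\big)G .
\]
Since $|X-q|\le\rho$, we have $|Z|\le(\rho+s)/2s$. Thus
\[
\partial_su=|\eta'|\,\frac{\rho+s}{2s^{3/2}}\ge|\nabla u|\,|Z|,
\]
which proves the monotonicity.

For $s\le R$, $u$ vanishes outside $B_{R+\Lambda\sqrt R}(p)$. With $a=\lb{X-q,\E}$,
\[
\int_0^\infty(4\pi s)^{\frac k2}G\,ds\le\int_0^\infty(4\pi s)^{-\frac12}\ee^{-\frac{(a-s)^2}{4s}}ds=\ee^{\frac{a-|a|}2}\le1 .
\]
Now (\ref{eq:vol}) follows from Fubini's theorem.
\end{proof}

\begin{corollary}\label{cor:vol}
The following hold.
\begin{itemize}
\item[(1)] The estimate (\ref{eq:uniform}) is true.
\item[(2)] A closed subset of $\Sigma$ is compact if, for some $\epsilon>0$, its intrinsic $\epsilon$-neighborhood has finite volume.
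\item[(3)] If $\alpha(\Sigma)<\infty$, then $\Sigma$ has finite entropy and is properly immersed.
\end{itemize}
\end{corollary}

\begin{proof}
As $s\to0$, $\Theta_{p,2}(s)$ tends to $(4\pi)^{-n/2}\int_{\R^n}\eta(|y|-2)\ee^{-|y|^2/4}dy>0$. By Lemma \ref{lem:mono},
\[
\Vol\big(B_{R+2\sqrt R}(p)\big)\ge c(n)R^{\frac{n+1}2}\qquad\text{for all }p\in\Sigma,\ R>0 .
\]
Taking $R=r/9$ gives (1). Taking $R$ small shows that a set as in (2) is totally bounded, hence compact.

Letting $R\to\infty$ in (\ref{eq:vol}) gives $\frac2{n+1}(4\pi)^{k/2}\Theta_{q,\Lambda}(s)\le\alpha(\Sigma)$ for all $q,\Lambda,s$. So the entropy is finite if $\alpha(\Sigma)$ is. In that case extrinsic balls contain finite volume, and (2) gives properness.
\end{proof}

\section{A sharp inequality for the mean curvature}

We call a nonzero compactly supported integral $k$-varifold in Euclidean space \textit{almost regular} if it satisfies two conditions. Its generalized mean curvature is bounded. Away from a closed set of $\cH^{k-1}$-measure zero, it is a multiplicity one $C^1$ submanifold, locally of class $W^{2,p}$ for all $p<\infty$.

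\begin{proposition}\label{prop:H}
If $M$ is almost regular and $|M|=|\Sp^k|r^k$, then
\[
\frac1{|M|}\int_M|\bH|^2\ge\frac{k^2}{r^2}.
\]
If equality holds, then $|\bH|$ is constant almost everywhere.
\end{proposition}

For $k=1$, $M$ is a union of closed curves, and the proposition follows from Fenchel's inequality $\int|\bH|\ge2\pi$ and the Cauchy--Schwarz inequality. So let $k\ge2$.

Let $\gamma$ be the standard Gaussian measure on $\R$. For $s\in\R$ and $h\ge0$, set
\[
\Psi(s,h)=\int(s+hw)_+^k\,d\gamma(w),\qquad b=\Psi(0,1)=\frac{(2\pi)^{k/2}}{|\Sp^k|}.
\]
The function $\Psi$ is continuous, and strictly increasing in $s$ where it is positive. So the equation $\Psi(\sigma(h),h)=b$ defines a continuous function $\sigma$ on $[0,\infty)$. Jensen's inequality gives $\sigma\le b^{1/k}$.

\begin{lemma}\label{lem:sigma}
There is $c>0$ such that $\sigma(h)\ge c(1-h^2)$, with equality only at $h=1$.
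\end{lemma}

\begin{proof}
Let $I_j(t)=\int_{-t}^\infty(t+w)^jd\gamma(w)$. For $j\ge1$ we have $I_j'=jI_{j-1}$ and $I_{j+1}=tI_j+jI_{j-1}$. Hence $y=I_k/I_{k-1}$ satisfies
\[
y'=k-y(y-t).
\]
The Cauchy--Schwarz inequality $I_k^2<I_{k+1}I_{k-1}$ says that $y(y-t)<k$. So $y$ is increasing, and $y_0=y(0)$ satisfies $y_0^2<k$.

Let $\phi=\sqrt{t^2+y_0^2}$. For $t<0$ we have $y<y_0<\phi$. For $t\ge0$, put $\tau=t/\phi\in[0,1)$. Then
\[
\phi'+\phi(\phi-t)=\tau+\frac{y_0^2}{1+\tau}<k,
\]
because the middle expression is convex in $\tau$ and is less than $k$ at $\tau=0$ and at $\tau=1$. By ODE comparison, $y>\phi$ for $t>0$.

The function $\omega(t)=\log I_k(t)-k\operatorname{arsinh}(t/y_0)$ has derivative $k/y-k/\phi$. It is therefore strictly increasing for $t<0$ and strictly decreasing for $t>0$, and $\omega(0)=\log b$. Take $c=y_0/2$ and $t=c(h^{-1}-h)$. Then $\operatorname{arsinh}(t/y_0)=-\log h$, so
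\[
\Psi\big(c(1-h^2),h\big)=h^kI_k(t)=\ee^{\omega(t)}<b\qquad\text{for }h\ne1 .
\]
The case $h=0$ is the limit $t\to\infty$. This proves the lemma.
\end{proof}

\begin{lemma}\label{lem:ABP}
If $M$ is almost regular, $a>0$ and $\int_M\sigma(|\bH|/a)>0$, then $|M|\ge|\Sp^k|(k/a)^k$.
\end{lemma}

\begin{proof}
By scaling we may take $a=1$. Fix $R>0$. Since $\bH$ is bounded, $M$ has mass at most $Cr^k$ in balls of radius $r\le1$. Cover the singular set by finitely many balls with $\sum r_i^{k-1}$ small, and cut off linearly around them. This gives a Lipschitz function $\varphi\ge0$, compactly supported in the regular part, with
\[
\int\varphi\,\sigma(|\bH|)>R\int|\nabla\varphi| .
\]
The function $\sigma$ is continuous and grows at most quadratically. So this inequality persists when we approximate $M$ near the support of $\varphi$ by a smooth submanifold in $C^1\cap W^{2,2}$, and then smooth $\varphi$. By the co-area formula and Sard's theorem, there is a smooth compact connected submanifold $D$, possibly with boundary, such that
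\[
|D|\le|M|+R^{-1},\qquad\int_D\sigma(|\bH|)>R\,|\partial D| .
\]
Choose a smooth $g\le\sigma(|\bH|)$ with $\int_Dg=R|\partial D|$. Solve $\Delta u=g$ on $D$, with outward normal derivative $R$ on $\partial D$.

For $|\xi|<R$, the function $u-\lb{\xi,X}$ attains its minimum at an interior point. There $\xi=\nabla u+y$ for a normal vector $y$, and $\nabla^2u-\lb{\mathrm{II},y}\ge0$, where $\mathrm{II}$ is the second fundamental form. At such a point, the map $(X,y)\mapsto\nabla u+y$ on the normal bundle has Jacobian
\[
\det\big(\nabla^2u-\lb{\mathrm{II},y}\big)\le k^{-k}\big(g-\lb{\bH,y}\big)_+^k
\]
(see \cite{B1}). Let $\gamma_R$ be the standard Gaussian measure of $\{|\xi|<R\}$. We apply the area formula, use $|\xi|^2\ge|y|^2$, and integrate first in $y$. This gives
\[
\gamma_R\le(2\pi)^{-\frac k2}k^{-k}\int_D\Psi(g,|\bH|)\le(2\pi)^{-\frac k2}k^{-k}\,b\,|D|=\frac{|D|}{k^k|\Sp^k|}.
\]
Now let $R\to\infty$.
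\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:H}]
Let $a=k/r$. If $\int\sigma(|\bH|/a)$ were positive, it would remain positive for a slightly smaller $a$, and Lemma \ref{lem:ABP} would give $|M|>|\Sp^k|r^k$. Hence, by Lemma \ref{lem:sigma},
\[
c\int_M\Big(1-\frac{|\bH|^2}{a^2}\Big)\le\int_M\sigma\Big(\frac{|\bH|}a\Big)\le0 .
\]
If the left side is zero, then $|\bH|=a$ almost everywhere.
\end{proof}

\section{Entropy and the sharp constant}\label{sec:const}

In this section we prove Theorems \ref{thm:growth} and \ref{thm:entropy}. We may assume that $p=0$ and that $\alpha=\alpha(\Sigma)$ is finite. By Corollary \ref{cor:vol}, the results of Section \ref{sec:bd} then apply.

\begin{lemma}\label{lem:split}
Every blow-down has the form $\cM=M\times\R\E$, where $M$ is an integral $k$-varifold in $\R^{N-1}$ with $\bH=-x^\perp/2$. Moreover,
\begin{equation}\label{eq:ent}
\lambda(\Sigma)=\lim_{s\to\infty}\Theta_0(s)=(4\pi)^{-\frac k2}\int_M\ee^{-\frac{|x|^2}4}.
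\end{equation}
\end{lemma}

\begin{proof}
The rescaled translators satisfy $\E^\perp=s_i^{-1/2}\bH$. By (A), $\E^\perp=0$ almost everywhere on $\cM$. Testing the first variation with $\varphi\E$ gives $\int_\cM\partial_z\varphi=0$ for all test functions $\varphi$. So $\cM$ is invariant under vertical translations, and it splits as claimed.

For each fixed $q$, the submanifolds $s_i^{-1/2}(\Sigma-q-s_i\E)$ converge to $\cM$ as measures, with uniformly bounded area ratios. Hence $\Theta_q(s_i)$ tends to the right side of (\ref{eq:ent}), which does not depend on $q$. As $\Theta_q$ is monotone and $\lambda(\Sigma)=\sup_{q,s}\Theta_q(s)$, we get (\ref{eq:ent}).
\end{proof}

\begin{lemma}\label{lem:mass}
Some blow-down $M\times\R\E$ satisfies $|M|\le\frac{n+1}2\alpha$.
\end{lemma}

\begin{proof}
Choose $r_i\to\infty$ realizing $\alpha$, and $\zeta\in C_c(\R)$ with $\zeta\ge0$ and $\int\zeta=1$. For $0<\tau<1$, set
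\[
\mu_i(\tau)=r_i^{-\frac n2}\int_{B_{r_i}(p)}\zeta\Big(\frac{z-\tau r_i}{\sqrt{r_i}}\Big).
\]
Then $\int_0^1\mu_i\le r_i^{-(n+1)/2}\Vol(B_{r_i}(p))$, while $\int_0^1\tau^{k/2}d\tau=\frac2{n+1}$. By Fatou's lemma, there is $\tau\in(0,1)$ such that, along a subsequence,
\[
\lim\mu_i(\tau)\le\frac{n+1}2\,\alpha\,\tau^{\frac k2}.
\]
Put $s_i=\tau r_i$. We may assume that $s_i^{-1/2}(\Sigma-s_i\E)$ converges to a blow-down $M\times\R\E$.

We claim that the part of $\Sigma$ outside $B_{r_i}(p)$ disappears in this limit. For fixed $\Lambda$ and large $i$ we have $s_i+\Lambda\sqrt{s_i}<r_i$. So the Gaussian area of that part, after rescaling, is at most $\lambda(\Sigma)-\Theta_{0,\Lambda}(s_i)$. The function $\Theta_{0,\Lambda}(s)$ is monotone in both $\Lambda$ and $s$, and its supremum is $\lambda(\Sigma)$ by (\ref{eq:ent}). The claim follows. Therefore
\[
\lim\mu_i(\tau)\ge\tau^{\frac n2}\int_{M\times\R\E}\zeta(\sqrt\tau\,z)=\tau^{\frac k2}|M| .\qedhere
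\]
\end{proof}

Fix $M$ as in Lemma \ref{lem:mass}. Huisken's formula for the flow $\sqrt{-t}\,M$ gives, for almost every $x\in M$,
\[
1\le(4\pi)^{-\frac k2}\int_{\sqrt2M}\ee^{-\frac{|y-x|^2}4}\,dy .
\]
The right side tends to zero as $|x|\to\infty$, because $|M|<\infty$. So $M$ has compact support. Testing its first variation with $x$ and with $\ee^{-|x|^2/4}x$ gives
\begin{equation}\label{eq:shr}
\int_M|\bH|^2=\frac k2|M|,\qquad\int_M\big(|x|^2-2k\big)\ee^{-\frac{|x|^2}4}=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
Apply the inequality $1\ge(1+w)\ee^{-w}$ with $w=(|x|^2-2k)/4$ and integrate over $M$. By (\ref{eq:shr}) and (\ref{eq:ent}),
\begin{equation}\label{eq:jensen}
|M|\ge\ee^{\frac k2}\int_M\ee^{-\frac{|x|^2}4}=(4\pi\ee)^{\frac k2}\lambda(\Sigma).
\end{equation}
The theorem follows from Lemma \ref{lem:mass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
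We proved (\ref{eq:uniform}) in Corollary \ref{cor:vol}, and the bowl has $\alpha=\beta_n$. It remains to show that $\alpha\le\beta_n$ forces $\Sigma$ to be a bowl.

Assume $\alpha\le\beta_n$, so that $|M|\le m_k$. By (\ref{eq:jensen}) and (\ref{eq:mk}), $\lambda(\Sigma)\le\lambda(\Sp^k)<2$. Thus $\Sigma$ is embedded, and $\cM=M\times\R\E$ has density less than $2$ everywhere.

Consider a tangent cone of $\cM$ that splits off $\R^{n-1}$. It is a union of at most three half-planes, counted with multiplicity. By (B) their number is even, so the cone is a multiplicity one plane. By Allard's theorem \cite{All} and stratification \cite{W1}, $\cM$ is smooth with multiplicity one outside a closed set of dimension at most $n-2$. This set is invariant under vertical translations, so $M$ is almost regular.

Write $|M|=|\Sp^k|r^k$, where $r^2\le2k$. Proposition \ref{prop:H} and (\ref{eq:shr}) give $k/2\ge k^2/r^2$. So $r^2=2k$, and equality holds in Proposition \ref{prop:H}. Hence $|x^\perp|^2=4|\bH|^2=2k$ almost everywhere. The second identity in (\ref{eq:shr}) now shows that $|x|^2=2k$ on $M$.

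Thus $M$ is stationary in the sphere of radius $\sqrt{2k}$ and has the mass of a great $k$-sphere. The cone over $M$ is then stationary with density one at its vertex, so it is a plane. Therefore $\cM$ is the multiplicity one cylinder, and $\lambda(\Sigma)=\lambda(\Sp^k)$ by (\ref{eq:ent}). By (C), $\Sigma$ is a bowl soliton.
\end{proof}

\section{Comparison with the bowl soliton}

We now work in $\R^{n+1}=\R^n\times\R$ and prove Theorem \ref{thm:comp}. We first treat hypersurfaces that minimize the weighted area $\int\ee^z$. We then enclose an arbitrary compact translator in a minimizer of almost no greater weighted area.

\subsection{An isoperimetric inequality}
We use rectifiable chains mod $2$ \cite[4.2.26]{F}. A compactly supported cycle of codimension one and finite mass bounds a unique bounded set of finite perimeter, and its mass is the perimeter of that set. For a bounded set $\Omega\subset\R^n\times\{0\}$ of finite perimeter, define
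\[
\cW(\Omega)=\inf\Big\{\int\ee^z\,d\|T\|\ :\ \partial T=\partial\Omega\Big\},
\]
where $T$ ranges over compactly supported $n$-chains mod $2$ in $\{z\le0\}$. Adding horizontal pieces to $T$ shows that
\begin{equation}\label{eq:lip}
|\cW(\Omega)-\cW(\Omega')|\le|\Omega\triangle\Omega'| .
\end{equation}
Let $D_R\subset\R^n$ be the closed ball of radius $R$ about the origin, and let $\Pi$ be the nearest point projection onto $D_R$.

\begin{proposition}\label{prop:iso}
Every such $\Omega$ satisfies $\cW(\Omega)\le\Phi(\Per\Omega)$.
\end{proposition}

\begin{proof}
Suppose this fails for a subset of some $D_R$. By (\ref{eq:lip}) and compactness in $BV$, the functional $\cW-\Phi(\Per)$ attains its maximum among subsets of $D_R$ at some $\Omega$. Put $\Gamma=\partial\Omega$, $A=\Per\Omega$ and $W=\cW(\Omega)$. Then $W>\Phi(A)$, and in particular $A>0$.

Let $Z$ be a smooth vector field on $\R^n$ and let $s\ge0$. Push $\Gamma$ forward by $x\mapsto\Pi(x+tZ)$ to obtain a cycle $\partial\Omega_t$ with $\Omega_t\subset D_R$. Since $\Pi$ is $1$-Lipschitz, $\Per\Omega_t\le A+t\int_\Gamma\dv_\Gamma Z+o(t)$. By maximality,
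\[
\cW(\Omega_t)\le W+t\,\Phi'(A)\int_\Gamma\dv_\Gamma Z+o(t).
\]
On the other hand, the homotopy $(\tau,x)\mapsto(\Pi(x+\tau Z),-s\tau)$, $0\le\tau\le t$, joins $\Gamma$ to $\partial\Omega_t-st\E$. Attaching a lowered competitor for $\cW(\Omega_t)$ gives
\[
W\le t\int_\Gamma\sqrt{s^2+|Z|^2}+\ee^{-st}\,\cW(\Omega_t)+o(t).
\]
Combining the two inequalities and letting $t\to0$, we obtain
\begin{equation}\label{eq:EL}
sW-\Phi'(A)\int_\Gamma\dv_\Gamma Z\le\int_\Gamma\sqrt{s^2+|Z|^2}.
\end{equation}
With $s=0$, this shows that $\Gamma$ has generalized mean curvature $|\bH|\le1/\Phi'(A)$. The left side of (\ref{eq:EL}) is then $sW+\Phi'(A)\int\lb{\bH,Z}$. By approximation in $L^1$, we may take $Z=\Phi'(A)\bH$ and $s=W/A$. The left side becomes $J=W^2/A+\Phi'(A)^2\int|\bH|^2$, and the right side is at most $\sqrt{AJ}$. Hence $J\le A$, that is,
\begin{equation}\label{eq:J}
\frac{W^2}{A^2}+\frac{\Phi'(A)^2}{A}\int_\Gamma|\bH|^2\le1 .
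\end{equation}

Next we check that $\Gamma$ is almost regular. There is $c>0$ with $\Phi(A)-\Phi(a)\ge c(A-a)$ for $0\le a\le A$. Compare $\Omega$ with $\Omega'\cap D_R$, where $\Omega'$ is any bounded set, and use (\ref{eq:lip}). This gives
\[
\Per\Omega\le\Per\Omega'+c^{-1}|\Omega\triangle\Omega'| .
\]
By the regularity theory for such almost minimizers \cite[Part III]{M}, $\Gamma$ is $C^{1,\gamma}$ outside a closed set that is empty for $n<8$ and has dimension at most $n-8$ otherwise. Since $\bH$ is bounded, the regular part is locally $W^{2,p}$.

So Proposition \ref{prop:H} applies to $\Gamma$. Together with (\ref{eq:J}) and (\ref{eq:Phi}), it gives $W\le\Phi(A)$, a contradiction.
\end{proof}

\subsection{The depth of a minimizer}
Let $\cC=D_R\times(-\infty,0)$. For $a>0$ and a set $F\subset\cC$ of locally finite perimeter, define
\[
\cA_a(F)=\int_{\partial^*F\cap\{z<0\}}\ee^{az}\,d\cH^n .
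\]
The top face of $F$ is not counted. Inclusions between sets are understood up to null sets. By the direct method, $\cA_a$ attains its minimum among the subsets of $\cC$ that contain a given bounded set.

\begin{lemma}\label{lem:depth}
Let $\delta,d>0$. Suppose that $\cA_a(F)<\infty$, and that $F$ minimizes $\cA_a$ among subsets of $\cC$ that agree with $F$ in $\{z>-\delta\}$. If $F\cap\{z<-\delta-d\}$ has positive measure, then
\[
\cA_a(F)\ge a^{-n}\ee^{-a\delta}P_0(ad).
\]
\end{lemma}

\begin{proof}
By scaling we may take $a=1$. Let $P(t)=\int_{\partial^*F\cap\{z<t\}}\ee^{z-t}$, which is positive for $t\ge-\delta-d$. Let $F_t\subset\R^n$ be the slice of $F$ at height $t$, and let $\Gamma_t=\partial^*F\cap\{z=t\}$. For almost every $t$, the slice $F_t$ is the trace of $F$ from both sides, and $A(t)=\cH^k(\Gamma_t)$ equals $\Per F_t$.

Take such a $t<-\delta$ and any competitor $T$ for $\cW(F_t)$. Projecting horizontally by $\Pi$ does not increase its weighted area, so we may assume that $T$ lies over $D_R$. Translate $T$ to height $t$, and replace $F\cap\{z<t\}$ by the set that it cuts off. Minimality and Proposition \ref{prop:iso} give
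\[
P(t)\le\cW(F_t)\le\Phi(A(t)).
\]

Vector fields $\zeta(z)\E$ supported in $\{z<-\delta\}$ preserve $\cC$. So $\int_{\partial^*F}(\zeta'\sin^2\theta+\zeta)\ee^z=0$. Letting $\zeta$ approach the indicator function of $(-\infty,t)$ and using the co-area formula, we get for almost every $t<-\delta$
\[
P(t)=\int_{\Gamma_t}\sin\theta,\qquad P'(t)+P(t)\ge\int_{\Gamma_t}\frac1{\sin\theta}\ge\frac{A(t)^2}{P(t)} .
\]
Put $\tau=P_0^{-1}\circ P$. Then $A\ge\Phi^{-1}(P)=L(\tau)$, and (\ref{eq:P0}) gives $P'\ge P_0'(\tau)>0$ almost everywhere on $[-\delta-d,-\delta]$. Since $\ee^tP$ is non-decreasing, the singular part of the derivative of $P$ is nonnegative. Hence $\tau$ is non-decreasing on this interval, with $\tau'\ge1$ almost everywhere. So $\tau(-\delta)\ge d$, and $\cA_1(F)\ge\ee^{-\delta}P(-\delta)\ge\ee^{-\delta}P_0(d)$.
\end{proof}

\subsection{Enclosing a compact translator}
Let $S$ be a compact immersed translator in $\{z\le0\}$ that meets $\{z=0\}$ transversally and exactly along $\partial S$. Let $h=-\min_Sz>0$, and let $S'\subset\R^n$ be the vertical projection of $S$. Choose $R$ with $S'\subset D_{R-2}$. Choose $\delta_0\in(0,1)$ so that the principal curvatures of $S$ are less than $1/\delta_0$ in absolute value. Write $d_S$ for the Euclidean distance to $S$.

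\begin{lemma}\label{lem:thick}
For any $a,\epsilon>0$, there are arbitrarily small $\delta>0$ and bounded sets $O_\delta\subset\cC$ that contain $\{d_S<\delta\}\cap\{z<0\}$ and satisfy $\cA_a(O_\delta)\le\int_S\ee^{az}+\epsilon$.
\end{lemma}

\begin{proof}
Let $F_S$ be the set of points of $\{z<0\}\setminus S$ from which a generic path to infinity in $\{z<0\}$ crosses $S$ an odd number of times. Put $O_t=F_S\cup(\{d_S<t\}\cap\{z<0\})$. Its boundary in $\{z<0\}$ lies in $\{d_S=t\}\setminus F_S$. By the co-area formula,
\[
\int_0^\delta\cA_a(O_t)\,dt\le\int_U\ee^{az},\qquad U=\{0<d_S<\delta,\ z<0\}\setminus F_S .
\]
The points of $U$ with a nearest point on $\partial S$ have volume $O(\delta^2)$. Every other $Y\in U$ has the form $X+t\nu$, where $t=d_S(Y)$ and $\nu$ is a unit normal at $X\in S$. Call such triples $(X,\nu,t)$ admissible.

Let $m(X)$ be the number of points of $S$ with the same image as $X$. Each of these points gives an admissible triple for $Y$. So the weights $1/m(X)$ of the triples over $Y$ add up to at least one.

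For fixed $X$ and $t$, at most $m(X)$ normals are admissible. This is clear if $m(X)\ge2$. Suppose $m(X)=1$ and both normals are admissible. Then the segment from $X-t\nu$ to $X+t\nu$ meets $S$ only at $X$, and does so transversally. So one of its endpoints lies in $F_S$, a contradiction.

The area formula for the map $(X,\nu,t)\mapsto X+t\nu$, with weight $1/m$, now gives $\int_U\ee^{az}\le\delta\int_S\ee^{az}+O(\delta^2)$. The lemma follows.
\end{proof}

For $F\subset\cC$, let $K_F$ be the support of Lebesgue measure restricted to $\{z<0\}\setminus F$, and set
\[
d_F(t)=\dist(S+t\E,K_F).
\]
This is a continuous function of $t$. The next lemma is the maximum principle that we need.

\begin{lemma}\label{lem:touch}
Suppose that $\cA_a(F)$ is finite and that $\cA_a(F)\le\cA_a(F')$ whenever $F\subset F'\subset\cC$. Suppose that $d=d_F(t)\in(0,\delta_0)$ is attained by points $X\in S\setminus\partial S$ and $Y=X+t\E+d\nu\in K_F$. Write $\nu_z=\lb{\nu,\E}$. If $z(Y)<0$ or $\nu_z>0$, then $(a-1)\nu_z\ge0$.
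\end{lemma}

\begin{proof}
The unit vector $\nu$ is normal to $S$ at $X$; extend it to a local unit normal field. Since $d<\delta_0$, the formula $\psi(X'+t\E+\tau\nu(X'))=\tau$, for $(X',\tau)$ near $(X,d)$, defines a smooth function near $Y$. It satisfies $|\nabla\psi|=1$, and $\psi\ge d$ on $K_F$. If $\kappa_i$ are the principal curvatures at $X$, then by (\ref{eq:tr})
\[
\Delta\psi(Y)=\sum\frac{\kappa_i}{1+d\kappa_i}\le\sum\kappa_i=\dv_S\nu=-\nu_z .
\]
Let $\tilde\psi=\psi+|\cdot-Y|^4$ and $\xi=\nabla\tilde\psi/|\nabla\tilde\psi|$. At $Y$ we have $\xi=\nu$ and $\ee^{-az}\dv(\ee^{az}\xi)\le(a-1)\nu_z$.

Suppose that $(a-1)\nu_z<0$. Choose a small ball $B$ about $Y$ on which $\dv(\ee^{az}\xi)<0$, and such that either $B\subset\{z<0\}$ or $\lb{\xi,\E}>0$ on $B$. For a generic small $\epsilon>0$, let
\[
Q=B\cap\{\tilde\psi<d+\epsilon\}\cap\{z<0\}\subset\cC .
\]
The set $Q\setminus F$ has positive measure, because $Y\in K_F$. It lies in $\{|\cdot-Y|^4<\epsilon\}$, so it is compactly contained in $B$. Apply the divergence theorem to it. The flux through $\{z=0\}$ is nonnegative, and $\xi$ is the outer normal along $\{\tilde\psi=d+\epsilon\}$. Hence
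\[
0>\int_{Q\setminus F}\dv(\ee^{az}\xi)\ge\cA_a(F\cup Q)-\cA_a(F),
\]
a contradiction.
\end{proof}

\begin{proposition}\label{prop:weighted}
We have $\int_S\ee^z\ge P_0(h)$.
\end{proposition}

\begin{proof}
Fix $0<a<1<b$ and $\epsilon>0$. Take $\delta<\min(\delta_0,h)$ and $O_\delta$ from Lemma \ref{lem:thick}. Let $F$ minimize $\cA_a$ among subsets of $\cC$ containing $O_\delta$. Then
\[
d_F(0)\ge\delta,\qquad\cA_a(F)\le\int_S\ee^{az}+\epsilon .
\]

\vspace{1mm}
\textit{Step 1: the top of $F$ covers the projection of $S$.} Let $\ell(t)=\frac\delta2-\frac{\delta t}{4h}$. We claim that $d_F>\ell$ on $[0,h]$. Otherwise there is a first $t>0$ with $d_F(t)=\ell(t)$. Let $X\in S$ and $Y=X+t\E+\ell(t)\nu\in K_F$ attain this distance. The function $t'\mapsto|Y-X-t'\E|-\ell(t')$ is positive for $t'<t$ and vanishes at $t$. So $\nu_z\ge\delta/4h>0$. Then $z(X)<z(Y)\le0$, so $X\notin\partial S$. Since $a<1$, this contradicts Lemma \ref{lem:touch}.

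Every point of $S'\times\{0\}$ lies on $S+t\E$ for some $t\in[0,h]$. So $F$ contains
\[
O'=\{z<0\}\cap\{\dist(\cdot,S'\times\{0\})<\delta/4\}.
\]
Let $F'$ minimize $\cA_b$ among subsets of $\cC$ containing $O'$. Since $z<0$ in $\cC$,
\begin{equation}\label{eq:chain}
\cA_b(F')\le\cA_b(F)\le\cA_a(F)\le\int_S\ee^{az}+\epsilon .
\end{equation}

\vspace{1mm}
\textit{Step 2: $F'$ encloses $S$.} Every point of $S'\times[-\delta/8,\infty)$ is at distance at least $\delta/8$ from $K_{F'}$. In particular $d_{F'}(h)\ge\delta/8$. Now let $\ell(t)=\frac\delta{32}(1+\frac th)$. We claim that $d_{F'}>\ell$ on $[0,h]$.

Otherwise there is a largest $t\in[0,h)$ with $d_{F'}(t)=\ell(t)$. Choose $X$, $Y$ and $\nu$ as before. This time $|Y-X-t'\E|>\ell(t')$ for $t'\in(t,h]$, so $\nu_z<0$. Since $\ell\le\delta/16$, we must have $z(X)+t<-\delta/8$. Hence $X\notin\partial S$ and $z(Y)<0$. Since $b>1$, this contradicts Lemma \ref{lem:touch}.

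\vspace{1mm}
\textit{Step 3: conclusion.} By Step 2, $F'$ contains a neighborhood of a lowest point of $S$. The obstacle $O'$ lies in $\{z>-\delta\}$. So Lemma \ref{lem:depth} applies to $F'$ with $d=h-\delta$. Together with (\ref{eq:chain}), it gives
\[
b^{-n}\ee^{-b\delta}P_0\big(b(h-\delta)\big)\le\int_S\ee^{az}+\epsilon .
\]
Let $\delta\to0$, then $\epsilon\to0$, and then $a,b\to1$.
\end{proof}

\subsection{Volume comparison and rigidity}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
We may assume that $V(h)<\infty$. By Corollary \ref{cor:vol}(2), the set $\{z\le t\}\subset\Sigma$ is compact for each $t<h$. If $t\in(0,h)$ is a regular value, Proposition \ref{prop:weighted} applies to a vertical translate of this set, whose depth is at least $t$. So $P(t)\ge P_0(t)$. By Sard's theorem and the left continuity of $P$, this holds for all $t\in(0,h]$. Now (\ref{eq:VP}) gives $V(h)\ge V_0(h)$.

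Suppose that $V(h)=V_0(h)$. Then $P=0$ on $(-\infty,0]$ and $P=P_0$ on $(0,h]$. So $z\ge0$ on $\Sigma$, and $V=V_0$ on $(0,h]$.

Near any point where $z=0$, the translator is the graph of a function $f\ge0$. At that point $D^2f\ge0$ and $\Delta f=1$, so $\det D^2f\le n^{-n}$. By Taylor expansion, any fixed neighborhood of the point contributes at least
\[
\big(n^n\det D^2f\big)^{-1/2}\in[1,\infty]
\]
to $\liminf_{t\to0}V(t)/V_0(t)$. Hence there is only one such point, the origin, and $D^2f=I/n$ there. For small $t>0$, the set $\{z\le t\}$ is therefore the graph of $f$ over a smooth convex domain $\Omega_t$.

Let $\nu(x)$ be the upward unit normal of this graph. The vector field $\ee^z\nu(x)$ is divergence free in $\Omega_t\times\R$, so it calibrates the graph there. Any competitor can be projected into this convex cylinder without increasing its weighted area. Thus $P(t)=\cW(\Omega_t)$, and Proposition \ref{prop:iso} gives $\Per\Omega_t\ge L(t)$. On the other hand, by (\ref{eq:flux}) and (\ref{eq:P0}),
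\[
(\Per\Omega_t)^2\le\int_{\{z=t\}}\sin\theta\int_{\{z=t\}}\frac1{\sin\theta}=P_0(P_0'+P_0)=L(t)^2 .
\]
So equality holds in the Cauchy--Schwarz inequality, and $\sin\theta$ is constant on $\{z=t\}$. Its value is $P_0(t)/L(t)$, the same as on the bowl.

It follows that $w=f_0^{-1}\circ f$ satisfies $|Dw|=1$ in a punctured neighborhood of the origin, where $w>0$, and that $w(0)=0$. This gives $w\le|x|$. Following the integral curves of $-Dw$ to the origin gives $|x|\le w$. Hence $f=f_0(|x|)$ near the origin.

Translators are real analytic and $\Sigma$ is connected, so $\Sigma$ is immersed into $\cB$. By completeness the immersion is a covering map. Since $\cB$ is simply connected, $\Sigma=\cB$.
\end{proof}

\end{document}
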